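# The forbidden subposet density always exists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{La}(n,P)/\binom{n}{\lfloor n/2\rfloor}$ converges for every finite poset $P$, and that the limit is approached by families on boundedly many middle levels. We also prove that there are $2^{(1+o(1))\mathrm{La}(n,P)}$ $P$-free families whenever $P$ is not an antichain. Both results hold for induced copies as well.

## 1. Introduction

Let $M_n=\binom n{\lfloor n/2\rfloor}$. Let $\mathrm{La}(n,P)$ and $\mathrm{La}^*(n,P)$ be the largest sizes of a family in $2^{[n]}$ with no weak, respectively no induced, copy of the poset $P$.

**Previous results.** Both functions are $O(M_n)$, by Erdős [5] and by Methuku and Pálvölgyi [15]. Bukh [3] and Griggs and Lu [8] conjectured that $\mathrm{La}(n,P)/M_n$ converges, and that the limit is the largest number $e(P)$ of consecutive levels that are always $P$-free. Convergence is known for special classes, such as tree posets [2,3] and most crowns [8,14]. Ellis, Ivan and Leader [4] disproved the predicted value, but the existence of the limit remained open. This was so even for the four-element diamond, where the ratio is asymptotically between $2.1479$ (Tompkins [19]) and $2.2072$ (Grósz, Methuku and Tompkins [9]).

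Gerbner, Nagy, Patkós and Vizer [7] conjectured that there are $2^{(e(P)+o(1))M_n}$ $P$-free families. After [4], the natural corrected prediction is $2^{(1+o(1))\mathrm{La}(n,P)}$. This is known for tree posets (see [11]). The best general bound is $2^{O(\mathrm{La}^*(n,P))}$ for $P$ not an antichain, due to Jiang, Longbrake and Yepremyan [12].

Ai, Liu and Song [1] recently proved convergence and sharp counting for a restricted problem, in which $P$ is graded of height $h$ and the families lie in exactly $h$ middle levels.

**New results.** We settle both questions with no restriction on the poset or the levels. Let $\mathcal C$ be a nonempty class of finite posets that is closed under isomorphism and induced subposets and omits at least one poset. A family is *allowed* if, ordered by inclusion, it belongs to $\mathcal C$, and *forbidden* otherwise. Let $\mathrm{ex}(n,\mathcal C)$ be the largest size of an allowed family in $2^{[n]}$. Both $\mathrm{La}$ and $\mathrm{La}^*$ are special cases.

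The *Lubell mass* of a function $\varphi$ on $2^J$ is
$$\lambda_J(\varphi)=\sum_{y\subseteq J}\varphi(y)\Big/\binom{|J|}{|y|}.$$
We identify families with their indicators and omit $J$ when it is clear. Thus $\lambda(F)$ is the expected number of members of $F$ on a random maximal chain, and $|F|\le\lambda(F)M_n$.

For $m\ge2W$, let $a(m,W)$ be the largest Lubell mass of an allowed family on the levels $\lfloor m/2\rfloor,\dots,\lfloor m/2\rfloor+W-1$ of $2^{[m]}$. Restricting to a random interval shows that $a(m,W)$ is nonincreasing in $m$. Put
$$\pi=\pi(\mathcal C)=\sup_W\ \lim_{m\to\infty}a(m,W).$$
Clearly $\liminf \mathrm{ex}(n,\mathcal C)/M_n\ge\pi$. In particular $\pi<\infty$, by [15].

**Theorem 1.** *We have $\mathrm{ex}(n,\mathcal C)=(\pi+o(1))M_n$. In particular, $\mathrm{La}(n,P)/M_n$ and $\mathrm{La}^*(n,P)/M_n$ converge for every finite poset $P$.*

**Theorem 2.** *The number of allowed families in $2^{[n]}$ is $2^{(\pi+o(1))M_n}$.*

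Theorem 1 does not evaluate $\pi$, but it reduces every such problem to boundedly many levels. We illustrate this with the crown $O_{2k}$, the height-two poset whose Hasse diagram is a $2k$-cycle. Patkós [17] notes that its induced extremal number had not been addressed for $k\ge3$.

**Corollary 3.** *For $k=4$ and every $k\ge6$, we have $\mathrm{La}^*(n,O_{2k})=(1+o(1))M_n$.*

**Method.** Parts of our argument resemble the proof of Patkós's embedding theorem for crowns [17]. He uses Lubell mass to classify inclusions by their size gap, treats bounded and large gaps separately, and certifies non-inclusions with reserved coordinates.

Here a gap dichotomy splits a family along a random chain into boundedly many thin, widely separated clusters. Reserved coordinates let us move all the clusters into one small cube while preserving the induced order. The main new step is a sorting argument that flattens each cluster onto boundedly many levels.

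**Conventions.** A set $X\subseteq[n]$ is *central* if $\big||X|-n/2\big|\le n^{2/3}$, and a family is central if all its members are. Only $o(M_n)$ sets are not central. We write $C_0\subset\dots\subset C_n$ for a uniformly random maximal chain. An interval $[S,S\cup J]$ with $S\cap J=\emptyset$ has *bottom* $S$ and *dimension* $|J|$. The *components* of a family are those of its comparability graph.

## 2. Flattening by sorting

A *sheet* in $2^{[m]}$ is a triple $(U,V,G)$ in which $V\subseteq U$ are up-sets and $G\subseteq U\setminus V$.

**Lemma 4.** *For all $K\ge1$ and $\eta>0$ there is $W$ such that the following holds for every $m$. Let $\gamma\ge0$, and let $\nu$ be a finite measure on sheets in $2^{[m]}$ such that, for all $x\subseteq[m]$ and $a\notin x$,*
$$\nu(x\notin U,\ x\cup\{a\}\in U)\le1,\qquad \nu(x\in U\setminus V)\le K,\qquad \nu(x\in G)\ge\gamma .$$
*Then any $W$ consecutive levels contain a family $G^*$ with $\lambda(G^*)\ge\gamma-\eta$, each component of which lies in the family $G$ of some sheet in the support of $\nu$.*

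*Proof.* We may assume $\eta<\gamma\le K$. Call a family *admissible* if its components have the stated property with respect to the original $\nu$. Subfamilies of admissible families are admissible, and so are unions of mutually incomparable admissible families. Every sheet used below has an admissible third entry.

**Normalisation.** Let $u(x)=\nu(x\in U)$. The function $|x|-u(x)+u(\emptyset)$ is nonnegative and increasing, so it is a nonnegative combination of indicators of up-sets. Adding the corresponding sheets $(U,U,\emptyset)$ to $\nu$, we may assume
$$u(x)=u(\emptyset)+|x|.\tag{1}$$
Define the *roughness* of $\nu$ as $\max_{|x|=|y|}\nu(x\in U,\ y\notin U)$. It is at most $m$, by (1) and because $y\notin U$ implies $\emptyset\notin U$.

**Sorting.** Fix $\delta>0$. Independently for each sheet $\sigma$, take a Poisson number of copies of $\sigma$ with mean $\delta\nu(\sigma)$. List the resulting sheets as $(U_j,V_j,G_j)$, $1\le j\le N$. Put
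$$\Phi=\sum_j1_{U_j},\qquad\Psi=\sum_j1_{V_j}.$$
For $1\le r\le N$ define a new sheet by
$$U^r=\{\Phi\ge r\},\qquad V^r=\{\Psi\ge r\},\qquad G^r=\Big\{x\in\bigcup_jG_j:\ \Phi(x)=r,\ \Psi(x)=r-1\Big\}.$$

Each $x\in G^r$ lies in $U_j\setminus V_j$ for exactly one $j$, and it lies in that $G_j$. If $x\subseteq y$ both belong to $G^r$, then every $1_{U_j}$ and every $1_{V_j}$ agrees on $x$ and $y$, since these functions are increasing and their sums agree. So $x$ and $y$ have the same index $j$. Hence $G^r$ is admissible.

By the Poisson law,
$$\mathbb P\Big(x\in\bigcup_rG^r\Big)=\delta\nu(x\in G)\,e^{-\delta\nu(x\in U\setminus V)}\ge\delta\big(\nu(x\in G)-\delta K^2\big).\tag{2}$$
Also, $\Phi(x)-\Phi(y)$ is a difference of independent Poisson variables, with
$$\mathbb E(\Phi(x)-\Phi(y))=\delta(|x|-|y|),\qquad \operatorname{Var}(\Phi(x)-\Phi(y))=\delta\,\nu\big(1_U(x)\ne1_U(y)\big).\tag{3}$$

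Let $\nu'(\sigma)$ be $\delta^{-1}$ times the expected number of $r$ with $(U^r,V^r,G^r)=\sigma$. Since $\sum_r1_{U^r}=\Phi$ and $\sum_r1_{V^r}=\Psi$, passing from $\nu$ to $\nu'$ preserves both $u(x)$ and $\nu(x\in U\setminus V)$. If $\nu$ has roughness at most $R$ and $|x|=|y|$, then (3) gives
$$\nu'(x\in U,\ y\notin U)=\frac{\mathbb E(\Phi(x)-\Phi(y))_+}{\delta}\le\frac{\sqrt{2\delta R}}{2\delta}.$$
Take $\delta=2/R$. Then $\nu'$ has roughness at most $R/2$, and by (2) the measure of $\{x\in G\}$ drops by at most $2K^2/R$.

Put $R_0=4K^2/\eta$ and choose $i$ with $2^iR_0\ge m$. Apply this step with $R=2^iR_0,2^{i-1}R_0,\dots,2R_0$. The losses sum to at most $\eta/2$. We obtain a measure of roughness at most $R_0$ with $\nu(x\in G)\ge\gamma-\eta/2$ for all $x$.

**Extraction.** Sort once more, with $\delta=\eta/(4K^2)$. Implied constants now depend only on $K$ and $\eta$. Fix $x_0$ in the lowest of the $W$ given levels.

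For $x$ in these levels, $\Phi(x)-\Phi(x_0)$ has mean in $[0,\delta W]$. Its variance is at most $\delta(W+2R_0)$, as one sees by passing through a subset of $x$ of size $|x_0|$. By Chebyshev's inequality, with probability $1-O(W^{-1/3})$ the value $\Phi(x)$ lies in
$$I=[\Phi(x_0)-W^{2/3},\ \Phi(x_0)+\delta W+W^{2/3}].$$
By (2), the families $G^r$ with $r\in I$, restricted to the given levels, have expected total mass at least $\delta W(\gamma-3\eta/4)-O(W^{2/3})$. There are at most $\delta W+O(W^{2/3})$ of them. For large $W$, one of them has mass at least $\gamma-\eta$ in some outcome. ∎

## 3. Fixing a few coordinates

Given distinct elements $d_1,\dots,d_N$, write $D=\{d_1,\dots,d_N\}$, and $d(x)=\{d_a:a\in x\}$ for $x\subseteq[N]$.

**Lemma 5.** *Fix $N$, $A$, $\beta>0$ and $x\subseteq[N]$. Let $|J|=L$, and let $\varphi:2^J\to[0,1]$ be supported on sizes in $[\beta L,(1-\beta)L]$, with $\lambda_J(\varphi)\le A$. For uniformly random distinct $d_1,\dots,d_N\in J$,*
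$$\mathbb E\,\big|\lambda_{J\setminus D}\big(\varphi(d(x)\cup\cdot)\big)-\lambda_J(\varphi)\big|\to0$$
*as $L\to\infty$, uniformly in $\varphi$.*

*Proof.* Let $\mu(y)=\varphi(y)/\binom L{|y|}$, and let $E_y$ be the event $y\cap D=d(x)$. We have $\mathbb P(E_y)=\binom{L-N}{|y|-|x|}/\binom L{|y|}$, which is bounded away from zero on the support of $\varphi$. The restricted mass equals
$$\sum_y\mu(y)\,1_{E_y}/\mathbb P(E_y),$$
so its mean is $\lambda_J(\varphi)$.

If $|y\cap y'|$ is within $L^{2/3}$ of $|y||y'|/L$, then $\mathbb P(E_y\cap E_{y'})=\mathbb P(E_y)\mathbb P(E_{y'})+o(1)$. By the hypergeometric tail bound, all other pairs have total $\mu\times\mu$ weight at most $2(L+1)^2e^{-2L^{1/3}}$. The total weight of all pairs is at most $A^2$. Hence the variance is $o(1)$. ∎

## 4. Moving a tame family into a small cube

A central family $F$ is *$(\eta,k)$-tame* if there is an increasing function $\rho:2^{[n]}\to\{0,\dots,k\}$ with
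$$\mathbb E\,\#\{\ell:\ C_\ell\in F,\ \rho(C_{\ell-k})=\rho(C_{\ell+k})\}\le\eta .$$
A sequence $(F_n)$, indexed by infinitely many $n$, is *tame* if for every $\eta>0$ there is $k$ such that $F_n$ is $(\eta,k)$-tame for all large $n$. Tameness passes to subfamilies. It also passes to unions of a fixed number of sequences, by adding the functions $\rho$.

**Proposition 6.** *Let $(F_n)$ be tame, with $\lambda(F_n)\ge\pi+\varepsilon$ for a fixed $\varepsilon>0$. Then there is a constant $B$ such that, for infinitely many $n$, there is a random forbidden family $H\subseteq F_n$ satisfying*
$$|H|\le B,\qquad\mathbb P(X\in H)\le\frac B{\binom n{|X|}},\qquad\mathbb P(X,Y\in H)\le\frac B{n\binom n{|X|}}\quad(X\ne Y).\tag{4}$$

Theorem 1 needs only the existence of $H$. The bounds (4) are used for Theorem 2.

*Proof.* **Step 1: gaps and constants.** Put $\eta=\varepsilon/20$, and take $k$ and $\rho=\rho_n$ from tameness. Call $\ell$ a *jump* if $\rho(C_{\ell-1})<\rho(C_\ell)$. A chain has at most $k$ jumps.

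Let $q_n(j)$ be the expected number of pairs of jumps at distance $j$. Pass to a subsequence on which $q_n(j)\to q(j)$ for every $j$. As $\sum_jq(j)\le k^2$, we can choose an integer $K>k$ with
$$2k\sum_{j>K-k}q(j)<\eta.\tag{5}$$
Now choose, in this order:

- $\beta\in(0,1/10)$ with $(1-5\beta)(\pi+18\eta)\ge\pi+17\eta$;
- $\theta=\eta/(Kk)$ and $c=\eta/(8Kk)$;
- $W$ from Lemma 4 with parameters $4K$ and $\theta$;
- $m\ge2kW$ with $a(m,kW)<\pi+\eta$;
- $N\ge m(2/\theta+3)^k/c$;
- $L$ sufficiently large, and then $n$ sufficiently large in the subsequence.

Write $F=F_n$ and $I=[2\beta L,(1-2\beta)L]\cap\mathbb Z$.

**Step 2: blocks.** For an interval $Q=[S,S\cup J]$ of dimension $L$, define an up-set in $2^J$ by
$$\mathcal U=\{y:\ \rho(S\cup y)>\rho(S),\ |y|\ge\beta L\}\ \cup\ \{y:\ |y|\ge(1-\beta)L\}.$$
Obtain $y^-$ and $y^+$ from $y$ by deleting, respectively adding, $K$ random elements within $J$. Put
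$$\varphi(y)=1[S\cup y\in F,\ |y|\in I]\cdot\mathbb P(y^-\notin\mathcal U,\ y^+\in\mathcal U),\qquad g(Q)=\lambda_J(\varphi).$$
A maximal chain enters $\mathcal U$ exactly once, so $g(Q)\le2K$. If $|y|\in I$, then $y^\pm\in\mathcal U$ if and only if $\rho(S\cup y^\pm)>\rho(S)$. So $g(Q)=0$ unless $\rho(S\cup J)>\rho(S)$, in which case we call $Q$ *active*.

For $e\in J$, define $\varphi_e(y)=1[y\notin\mathcal U,\ y\cup\{e\}\in\mathcal U]$ on $2^{J\setminus\{e\}}$, and let $w_Q(e)$ be its Lubell mass. Then $w_Q(e)/L$ is the probability that a random maximal chain enters $\mathcal U$ by adding $e$. Hence
$$\frac1L\sum_{e\in J}w_Q(e)=1.\tag{6}$$

Choose random distinct $d_1,\dots,d_N\in[n]$, a random maximal chain $(Z_z)$ in $2^{[n]\setminus D}$, and a random residue modulo $L-N$. The *blocks* are the intervals
$$Q_z=[Z_z,\ Z_{z+L-N}\cup D],$$
where $0\le z\le n-L$ lies in the chosen residue class. Each $Q_z$ is a uniformly random interval with bottom size $z$ and dimension $L$. Given this interval, $(d_1,\dots,d_N)$ is a uniformly random tuple of distinct elements of its set $J$.

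The expected number of active blocks is at most $kL/(L-N)\le2k$. Moreover,
$$\mathbb E\sum_Qg(Q)=\frac1{L-N}\sum_{i\in I}\mathbb E\,\#\{\ell:\ C_\ell\in F,\ \rho(C_{\ell-i})=\rho(C_{\ell-K})<\rho(C_{\ell+K})\}.$$
Suppose $C_\ell\in F$ and there is a jump in $(\ell-k,\ell+k]$. Then $\ell$ is counted unless there is also a jump in $(\ell-i,\ell-K]$. Two such jumps are at a distance in $(K-k,L+k]$, and each pair of jumps accounts for at most $2k$ values of $\ell$. By tameness and (5), each expectation on the right is at least $\lambda(F)-2\eta$. Therefore
$$\mathbb E\sum_Qg(Q)\ge\pi+17\eta.\tag{7}$$

**Step 3: sheets from a block.** Fix a block $Q=[S,S\cup J]$ and the tuple $d$. For $K\le j\le L-N-K$, choose random nested sets $Y^-\subset Y\subset Y^+\subseteq J\setminus D$ of sizes $j-K$, $j$, $j+K$. They define a sheet in $2^{[N]}$:
$$U=\{x:d(x)\cup Y^+\in\mathcal U\},\qquad V=\{x:d(x)\cup Y^-\in\mathcal U\},$$
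$$G=\{x\in U\setminus V:\ S\cup Y\cup d(x)\in F,\ |x|+j\in I\}.$$
Let $\nu_Q$ be the sum over $j$ of the laws of these sheets. Realising all the triples on one chain shows that $\nu_Q(x\in U\setminus V)\le2K$.

Call $Q$ *regular* if, for all $x\subseteq[N]$ and $a\notin x$,
$$|\nu_Q(x\in G)-g(Q)|\le\theta,\tag{8}$$
$$\nu_Q(x\notin U,\ x\cup\{a\}\in U)\le w_Q(d_a)+\theta\quad\text{whenever }w_Q(d_a)\le2.\tag{9}$$
We claim that, given the interval $Q$, it is regular with probability $1-o(1)$ as $L\to\infty$, uniformly in $Q$ and $n$.

For (8), symmetry shows that the mean of $\nu_Q(x\in G)$ over $d$ is exactly $g(Q)$. Given $y=d(x)\cup Y$ with $|y|\in I$, the sets $d(x)\cup Y^\pm$ are distributed as $y^\pm$ conditioned on the changed elements avoiding $D$. That condition has probability $1-o(1)$, so
$$\nu_Q(x\in G)\le(1+o(1))\,\lambda_{J\setminus D}\big(\varphi(d(x)\cup\cdot)\big).$$
By Lemma 5, the positive part of $\nu_Q(x\in G)-g(Q)$ has mean $o(1)$. The negative part has the same mean.

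For (9), the left side is at most $\lambda_{J\setminus D}(\varphi_{d_a}(d(x)\cup\cdot))$. Condition on $d_a$ and apply Lemma 5 on $J\setminus\{d_a\}$, with $A=2$ and with $\beta/2$ in place of $\beta$. A union bound over $x$ and $a$ proves the claim.

*Keep* the block $Q_z$ if it is regular and $\rho(Z_{z+L-N})>\rho(Z_z)$. At most $k$ blocks are kept. A regular block that is not kept has $\nu_Q(\emptyset\in G)=0$, so $g(Q)\le\theta$. Thus the expected sum of $g(Q)$ over discarded blocks is at most
$$2k(\theta+2K\cdot o(1))\le3\eta.\tag{10}$$

**Step 4: choosing coordinates.** For $a\in[N]$ put
$$s_a=\sum_{Q\text{ kept}}g(Q)\,(2-w_Q(d_a))_+\ \le\ 4Kk.$$
By (6), (7) and (10), $\mathbb Es_a\ge\pi+11\eta$. Hence $\mathbb P(s_a\ge\pi+10\eta)\ge2c$. So, with probability at least $c$, at least $cN$ indices satisfy $s_a\ge\pi+10\eta$. Call this event *success*, and suppose it occurs.

For each such index $a$ and each kept block $Q$, record $w_Q(d_a)$ rounded up to a multiple of $\theta$, or record $\infty$ if $w_Q(d_a)>2$. By the choice of $N$, some set $A$ of $m$ such indices has identical records. Fix $a\in A$.

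Consider a kept block with a finite record, and let $w$ be that record plus $\theta$. Restrict its sheets to $2^A$ and multiply $\nu_Q$ by $(2-w)_+$. Since $w(2-w)_+\le1$, the result satisfies the hypotheses of Lemma 4, with $4K$ in place of $K$ and with
$$\gamma=(2-w)_+(g(Q)-\theta)_+\ \ge\ g(Q)(2-w_Q(d_a))_+-6K\theta.$$

Split the $kW$ levels of $2^A$ starting at $\lfloor m/2\rfloor$ into $k$ windows of $W$ levels. Assign distinct windows to these blocks, in increasing order of $z$. Apply Lemma 4 to each block in its window, and let $G^*$ be the union of the resulting families. Blocks with record $\infty$ contribute nothing to $s_a$, so
$$\lambda(G^*)\ge s_a-7Kk\theta\ge\pi+3\eta>a(m,kW).$$
Hence $G^*$ is forbidden.

**Step 5: embedding $G^*$ in $F$.** Each component of the family built from $Q_z$ lies in the third entry of one sheet of that block. So there is a set $\zeta$, with $Z_z\subseteq\zeta\subseteq Z_{z+L-N}$, such that $d(x)\cup\zeta\in F$ for all $x$ in the component. This defines a map $x\mapsto d(x)\cup\zeta(x)$ from $G^*$ to $F$.

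Suppose $x\subseteq x'$. If they lie in the same window, then $\zeta(x)=\zeta(x')$. Otherwise $x$ comes from an earlier block, and $\zeta(x)\subseteq\zeta(x')$. In both cases their images are nested. Conversely, inclusion of the images implies $x\subseteq x'$, by intersecting with $D$. The image $H$ is therefore isomorphic to $G^*$. It is forbidden and has at most $2^m$ members.

Finally, $H$ lies in the union $\mathcal B$ of all the blocks. The law of $\mathcal B$ is invariant under permutations of $[n]$, and $\mathcal B$ has at most $B_0=(L+1)2^L$ members on each level. So $\mathbb P(X\in\mathcal B)\le B_0/\binom n{|X|}$.

Any two central members of $\mathcal B$ intersect. A pair $(X,Y)$ of distinct intersecting central sets has an orbit of size at least $\frac n3\binom n{|X|}$. So $\mathbb P(X,Y\in\mathcal B)\le3B_0^2/\big(n\binom n{|X|}\big)$. Conditioning on success multiplies these bounds by at most $1/c$, which gives (4). ∎

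## 5. Allowed families are tame

For weak copies this is immediate. If a central family $F$ has no weak copy of $P$, let $\rho(X)$ be the number of sets in a longest chain of members of $F$ contained in $X$. Then $\rho<|P|$, and $\ell$ is a jump whenever $C_\ell\in F$. So Proposition 6 already proves that $\mathrm{La}(n,P)/M_n$ converges.

For general $\mathcal C$, fix a poset $P\notin\mathcal C$ with $h\ge2$ elements, and $h$ linear extensions whose intersection is its order. We use the theorem of Klazar and Marcus [13] in the following form.

> There is $\kappa_0$ such that every subset of $\{0,\dots,T-1\}^h$ with more than $\kappa_0T^{h-1}$ points contains points $(v^p)_{p\in P}$ whose $i$th coordinates are distinct and ordered as in the $i$th linear extension, for every $i$.

**A random grid.** The following construction adapts that of [15]. Fix $r\ge1$ and put $T=\lfloor n/(4hr)\rfloor$. Choose $s$ uniformly from $\lfloor n/4\rfloor+\{0,\dots,2r-1\}$. Choose at random a set $S$ of size $s$ and $h$ ordered lists of $2rT$ elements each, all disjoint.

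For $v\in\{0,\dots,T-1\}^h$, let $X_v$ consist of $S$ and the first $2rv_i$ elements of list $i$, for each $i$. Let $Q_v$ be the interval with bottom $X_v$ whose free elements are the next $r$ elements of each list.

If $v_i<v'_i$ for all $i$, then every member of $Q_v$ is contained in every member of $Q_{v'}$. If $v_i>v_i'$ for some $i$, then no member of $Q_v$ is contained in a member of $Q_{v'}$. This gives the first of two facts.

**(G1)** A family meeting more than $\kappa_0T^{h-1}$ of the intervals $Q_v$ contains an induced copy of $P$.

**(G2)** If $|\ell-n/2|\le2n^{2/3}$ and $n$ is large, the expected number of $v$ with $|X_v|=\ell$ lies between $\kappa_1T^{h-1}/r$ and $T^{h-1}$. Here $\kappa_1>0$ depends only on $h$.

For (G2), note that $s\equiv\ell\pmod{2r}$ with probability $1/(2r)$. The required value of $\sum v_i$ is then $hT/2+o(T)$, so any $h-1$ coordinates within $T/(4h)$ of $T/2$ extend to a solution.

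**Lemma 7.** *For every $\eta>0$ there is $k$ such that, for large $n$, every central allowed family $F\subseteq2^{[n]}$ is $(3\eta,k)$-tame.*

*Proof.* **Most members have many neighbours.** Put $b=hr$. Let $\omega$ be the sum, over all $\ell$, of the uniform probability measures on $b$-dimensional intervals with bottom size $\ell$. By (G1) and (G2),
$$\omega(Q\cap F\ne\emptyset)\le\kappa_0r/\kappa_1.$$
For central $X$ we have $\omega(X\in Q)=2^b/\binom n{|X|}$. Taking $r=1$ shows that $\lambda(F)\le\kappa_0/\kappa_1$.

Call $X\in F\cap Q$ *poor in $Q$* if every $Y\in F\cap Q$ has $|Y\setminus X|<h$. Any two sets that are poor in $Q$ differ in fewer than $2h$ elements, so there are at most $(b+1)^{2h}$ of them. Hence
$$\sum_{X\in F}\frac{\omega(X\text{ is poor in }Q\mid X\in Q)}{\binom n{|X|}}\le2^{-b}(b+1)^{2h}\,\frac{\kappa_0r}{\kappa_1}.$$
Fix $r$ so large that this is at most $\eta/2$. Outside a subfamily of mass $\eta$, each $X\in F$ is then poor with conditional probability at most $1/2$.

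For such an $X$, a union bound over the members of $Q$ gives $i\le b$ and $h\le j\le b$ with
$$\mathbb P\big((X\setminus A)\cup B\in F\big)\ge\gamma:=2^{-b-1}.\tag{11}$$
Here $A$ is a random $i$-subset of $X$, and $B$ is an independent random $j$-subset of $[n]\setminus X$.

**A greedy rank function.** This step is in the spirit of Tomon [18]. Label $P$ by $1,\dots,h$ along a linear extension. For a tuple $e=(e_1,\dots,e_h)$ of distinct elements of $[n]$, let $E$ be its set of entries and let $E_t=\{e_p:p\le_Pt\}$. Let $\rho_e(X)$ be the largest $t\ge0$ for which there are sets
$$Z_1\subseteq\dots\subseteq Z_t\subseteq X\setminus E\quad\text{with}\quad Z_p\cup E_p\in F\ \text{ for all }p\le t.$$
The function $\rho_e$ is increasing. It is less than $h$, since $t=h$ would give an induced copy of $P$. By maximality,
$$Z\cap E=\emptyset\ \text{ and }\ Z\cup E_t\in F\quad\Longrightarrow\quad\rho_e(Z)\ne t-1.\tag{12}$$

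Let $X$ satisfy (11), and choose $e$ at random. With probability at least $3^{-h}$ it avoids $X$; condition on this. For $E'\subseteq E$, let $f(E')$ be the probability in (11) conditioned on $B\supseteq E'$. Then $\mathbb Ef(E)\ge\gamma$ and $\mathbb E[f(E)\mid E_t]=f(E_t)$. With $\gamma'=\gamma^2/(8h)$, we get
$$\mathbb P(f(E)\ge\gamma/2)\ge\frac\gamma2,\qquad\mathbb P\big(f(E)\ge\gamma/2,\ f(E_t)<\gamma'\big)\le\frac{2\gamma'}\gamma=\frac\gamma{4h}.$$
So, with probability at least $\gamma/4$, we have $f(E_t)\ge\gamma'$ for all $t$.

For such an $e$, take $t=\rho_e(X)+1$. Condition on $B\supseteq E_t$, and put $B'=B\setminus E_t$ and $Z=(X\setminus A)\cup B'$. With probability at least $\gamma'-o(1)$, (12) applies and gives $\rho_e(Z)\ne\rho_e(X)$. Both $X$ and $Z$ lie between $X\setminus A$ and $X\cup B'$. Therefore
$$\mathbb P\big(\rho_e(X^-)<\rho_e(X^+)\big)\ge\gamma'/2,\tag{13}$$
where $X^-$ and $X^+$ arise from $X$ by deleting and adding $b$ random elements.

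**Amplification.** Let $\rho$ be the sum of $\rho_e$ over $R$ independent tuples. A set satisfying (11) fails (13) for all these tuples with probability at most $(1-3^{-h}\gamma/4)^R$. Since $\lambda(F)$ is bounded, we can fix a constant $R$ and the tuples so that (13) holds for $\rho$ outside a subfamily of mass $2\eta$.

For each remaining $X$, either adding or deleting $b$ random elements changes $\rho$ with probability at least $\gamma'/4$. A fixed number $R'$ of disjoint random batches of $b$ elements is within $o(1)$ of independent in total variation. By monotonicity, for $\ell=|X|$,
$$\mathbb P\big(\rho(C_{\ell-R'b})=\rho(C_{\ell+R'b})\mid C_\ell=X\big)\le(1-\gamma'/4)^{R'}+o(1).$$
Take $R'$ large and $k=\max(Rh,R'b)$. ∎

**Proof of Theorem 1.** The lower bound was noted in the introduction. Suppose $\mathrm{ex}(n,\mathcal C)\ge(\pi+2\varepsilon)M_n$ for infinitely many $n$. Deleting noncentral sets gives allowed families of Lubell mass at least $\pi+\varepsilon$. They form a tame sequence by Lemma 7. By Proposition 6, some of them contain a forbidden subfamily, a contradiction. ∎

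## 6. Counting

We use the hypergraph container lemma of Balogh, Morris and Samotij and of Saxton and Thomason [10], in the form given by Nenadov and Pham [16, Lemma 2.1].

> For all $B$ and $K$ there is $\delta>0$ with the following property. Let $p\in(0,1]$, and let $H$ be a random nonempty subset of a finite set $V$. Suppose $|H|\le B$ and $\mathbb P(I\subseteq H)\le Kp^{|I|-1}/|V|$ for all nonempty $I$. Then every $F\subseteq V$ containing no possible value of $H$ satisfies $F\subseteq S\cup f(S)$ for some $S\subseteq F$ with $|S|\le Bp|V|$. Here $f(S)\subseteq V$ depends only on $S$, and $|f(S)|\le(1-\delta)|V|$.

We call the sets $S\cup f(S)$ *containers*. To *thin* a family, retain each member $X$ independently with probability $\binom n{|X|}/M_n$.

**Proof of Theorem 2.** Subfamilies of an extremal family give the lower bound. For the upper bound it suffices to count central allowed families.

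**Step 1: containers of size $O(M_n)$** (compare [12]). Let $V$ be central with $|V|\ge\kappa M_n$, where $\kappa$ is a large constant. Take the random grid with $r=h$. Thin $V$ independently, and let $\Gamma$ consist of the retained sets of the form $X_v$. By (G2) and symmetry,
$$\mathbb P(X\in\Gamma)=\Theta(T^{h-1}/M_n)\qquad(X\in V).$$

Two distinct grid sets $X,Y$ share at least $n/5$ elements and both miss at least $n/5$ common elements. One of $X\setminus Y$ and $Y\setminus X$ has at least $2h$ elements. So the orbit of $(X,Y)$ has size $\Omega\big(n^{2h}\binom n{|X|}\big)$. The grid has at most $T^{2h-2}$ pairs of given sizes, whence
$$\mathbb P(X,Y\in\Gamma)=O(n^{-h}T^{h-1}/M_n).$$

By (G1), we can greedily extract disjoint induced copies of $P$ from $\Gamma$ until at most $\kappa_0T^{h-1}$ sets remain. For large $\kappa$, the expected number of extracted copies is $\Omega(T^{h-1}|V|/M_n)$. Choose a copy $H$ with probability proportional to its probability of being extracted. Then
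$$\mathbb P(X\in H)=O(1/|V|),\qquad\mathbb P(X,Y\in H)=O(n^{-h}/|V|).$$
So the container lemma applies with $p=1/n$.

Start with all central sets and iterate for $O(\log n)$ rounds. This covers the central allowed families by
$$\exp\big(O(2^n\log^2n/n)\big)=2^{o(M_n)}$$
containers, each of size at most $\kappa M_n$.

**Step 2: a tame container.** Suppose that, for some $\varepsilon>0$ and infinitely many $n$, there are at least $2^{(\pi+5\varepsilon)M_n}$ central allowed families. Then one container includes a collection $\mathfrak F$ of at least $2^{(\pi+5\varepsilon-o(1))M_n}$ of them.

Choose $F_0,\dots,F_s$ independently and uniformly from $\mathfrak F$, and let $p_X=\mathbb P(X\in F_0)$. Then
$$\mathbb E\,|F_0\setminus(F_1\cup\dots\cup F_s)|=\sum_Xp_X(1-p_X)^s\le\kappa M_n/s.$$
Fix $\mathcal T_n=F_1\cup\dots\cup F_s$ so that at least half of the families $F\in\mathfrak F$ have $|F\setminus\mathcal T_n|\le2\kappa M_n/s$. For a large constant $s$, there are at most $2^{\varepsilon M_n}$ possibilities for such a difference within the container. Hence $\mathcal T_n$ has at least $2^{(\pi+4\varepsilon-o(1))M_n}$ allowed subfamilies. The sequence $(\mathcal T_n)$ is tame by Lemma 7.

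**Step 3: shrinking it.** There is a single $B$ such that, for large $n$, every subfamily of $\mathcal T_n$ of mass at least $\pi+\varepsilon$ has a random forbidden subfamily satisfying (4). Otherwise, counterexamples for $B=1,2,\dots$ with increasing $n$ would form a tame sequence contradicting Proposition 6.

Let $V\subseteq\mathcal T_n$ with $|V|\ge(\pi+2\varepsilon)M_n$. After thinning, its Lubell mass has mean $|V|/M_n$ and variance $o(1)$. So the mass is at least $\pi+\varepsilon$ with probability at least $1/2$. Conditioning on this and applying (4) gives a random forbidden $H\subseteq V$ with $|H|\le B$ and
$$\mathbb P(X\in H)\le\frac{2B}{M_n},\qquad\mathbb P(X,Y\in H)\le\frac{2B}{nM_n}.$$
As $|V|\le\kappa M_n$, the container lemma applies with $p=n^{-1/B}$.

After $O(1)$ rounds, the allowed subfamilies of $\mathcal T_n$ are covered by $2^{o(M_n)}$ containers of size at most $(\pi+2\varepsilon)M_n$. This contradicts Step 2. ∎

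## 7. Induced crowns

**Proof of Corollary 3.** The middle level gives the lower bound. By Theorem 1, it suffices to find an induced $O_{2k}$ in any family $F$ of mass at least $1+\varepsilon$ on $W$ middle levels, where $W$ and $\varepsilon$ are fixed and $n$ is large.

A random chain contains at least $\varepsilon$ pairs from $F$ in expectation. So $\mathbb P(C_{\ell-j},C_\ell\in F)\ge\varepsilon/W^2$ for some $\ell$ and some $1\le j<W$.

Take a random $\ell$-set $Y$ and three random disjoint $j$-subsets $B_1,B_2,B_3$ of it. By convexity, $Y$ and all three sets $Y\setminus B_i$ lie in $F$ with probability at least $(\varepsilon/W^2)^3-o(1)$. Fix a value of $S=Y\setminus(B_1\cup B_2\cup B_3)$ for which this bound holds conditionally. A positive proportion of the $3j$-tuples outside $S$ then list such a triple $(B_1,B_2,B_3)$.

By Erdős's theorem [6], a set of tuples of fixed length and positive density contains a product of disjoint $k$-element sets. Grouping coordinates gives disjoint $j$-sets $B_{i,a}$, for $i\in[3]$ and $0\le a<k$, such that $F$ contains every set
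$$S\cup B_{1,a}\cup B_{2,b}\cup B_{3,c},$$
and every set obtained from one of these by omitting one of the last three terms. These sets correspond to the points and the axis-parallel lines of $\{0,\dots,k-1\}^3$, and inclusion corresponds to incidence.

For $k=2s\ge4$, take the cyclic sequence
$$(0,0,0),(1,0,0),(1,1,0),\dots,(s-1,s-1,0),\ (0,s-1,0).$$
For $k=2s+3\ge7$, take
$$(0,0,0),(1,0,0),(1,1,0),\dots,(s,s-1,0),\ (s,s-1,1),(s,0,1),(0,0,1).$$
In both sequences the initial staircase increases the first two coordinates alternately. Consecutive points span an axis-parallel line containing no other listed point. The $k$ points and these $k$ lines give an induced $O_{2k}$. ∎

## References

1. J. Ai, M. Liu, Z. Song, *Forbidden graded posets in middle levels: supersaturation, enumeration and randomness*, arXiv:2610.28413.
2. E. Boehnlein, T. Jiang, *Set families with a forbidden induced subposet*, Combin. Probab. Comput. 21 (2012).
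3. B. Bukh, *Set families with a forbidden subposet*, Electron. J. Combin. 16 (2009), R142.
4. D. Ellis, M.-R. Ivan, I. Leader, *Turán densities for daisies and hypercubes*, Bull. London Math. Soc. 56 (2024).
5. P. Erdős, *On a lemma of Littlewood and Offord*, Bull. Amer. Math. Soc. 51 (1945).
6. P. Erdős, *On extremal problems of graphs and generalized graphs*, Israel J. Math. 2 (1964).
7. D. Gerbner, D. Nagy, B. Patkós, M. Vizer, *Supersaturation, counting, and randomness in forbidden subposet problems*, arXiv:2007.06854.
8. J. Griggs, L. Lu, *On families of subsets with a forbidden subposet*, Combin. Probab. Comput. 18 (2009).
9. D. Grósz, A. Methuku, C. Tompkins, *An upper bound on the size of diamond-free families of sets*, J. Combin. Theory Ser. A 156 (2018).
10. J. Balogh, R. Morris, W. Samotij, *Independent sets in hypergraphs*, J. Amer. Math. Soc. 28 (2015); D. Saxton, A. Thomason, *Hypergraph containers*, Invent. Math. 201 (2015).
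11. T. Jiang, S. Longbrake, S. Spiro, L. Yepremyan, *Tree posets: supersaturation, enumeration, and randomness*, arXiv:2406.11999.
12. T. Jiang, S. Longbrake, L. Yepremyan, *On the number of families avoiding a subposet*, preprint (2026), as described in [1].
13. M. Klazar, A. Marcus, *Extensions of the linear bound in the Füredi–Hajnal conjecture*, Adv. in Appl. Math. 38 (2007).
14. L. Lu, *On crown-free families of subsets*, arXiv:1206.6258.
15. A. Methuku, D. Pálvölgyi, *Forbidden hypermatrices imply general bounds on induced forbidden subposet problems*, arXiv:1408.4093.
16. R. Nenadov, H. T. Pham, *Short proof of the hypergraph container theorem*, arXiv:2408.08514.
17. B. Patkós, *Anti-Ramsey forbidden poset problems*, arXiv:2603.10610.
18. I. Tomon, *Forbidden induced subposets of given height*, arXiv:1708.07711.
19. C. Tompkins, *An improved lower bound for diamond-free families*, arXiv:2607.09497.
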